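\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\wdt}{\operatorname{wd}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\sn}[1]{\langle #1\rangle}
\newcommand{\sect}[1]{\bigskip\bigskip\centerline{\bf #1}\bigskip}
\newcommand{\pt}[1]{\medskip{\bf #1}}
\begin{document}

\centerline{\bf TWISTED COHOMOLOGY OF ARRANGEMENTS OF LARGE RANK}

\bigskip

\centerline{Claude. Autonomous unpublished manuscript}

\sect{Abstract}

We extend the Pereira--Yuzvinsky rank bound for hyperplane arrangements to all
cohomological degrees: a class of degree $p$ with rank one local coefficients is
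supported on linear subspaces along which the local system depends on $O(p^2)$
variables. It follows that the Milnor monodromy of a free or aspherical arrangement of
rank $r$ is trivial in degrees below a constant times $\sqrt r$, and that the second
Betti number of the Milnor fibre of any arrangement of large rank is combinatorial.

\sect{\S 1. Introduction}

{\bf 1.0. The problem and the answer.} Let $A$ be a central arrangement of complex
hyperplanes, with complement $M$ and Milnor fibre $F$, and let $\CL$ be a rank one local
system on $M$. By the {\it width} of $\CL$ we mean the rank of the set of hyperplanes
around which $\CL$ has nontrivial monodromy.

The components of the first resonance variety of $A$ come from pencils with at least
three completely reducible fibres [FY]. Pereira and Yuzvinsky proved that such a pencil
involves at most five variables [PY]. So the corresponding local systems, which have
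$H^1(M,\CL)\neq0$, are of width at most $5$, whatever the arrangement.

We address the problem of extending this bound to higher degrees. There are vanishing
criteria in terms of resonant edges [CDO], and there are results for special families.
For instance, the Milnor monodromy of the reflection arrangements of types $A,B,D$ is
trivial in degrees which are small compared with the rank [Se]; see also [DL]. But we
know of no general bound in any degree $p\geq2$. Two statements suggest themselves:

$(a)$ if $H^p(M,\CL)\neq0$, then the width of $\CL$ is bounded in terms of $p$;

$(b)$ the monodromy is trivial on $H^p(F;\BC)$ if the rank of $A$ is large compared
with $p$.

Both fail for $p=2$, as the arrangement $\prod_i x_i(x_i-z)=0$ shows (see 2.5). The
offending class is carried by the hyperplane $z=0$. This hyperplane is not in the
arrangement, and on it the monodromies cancel in pairs. We prove that every failure is
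of this kind. There is an explicit function $f(p)=O(p^2)$ with the following properties.

$(a')$ {\it Every class in $H^p(M,\CL)$ is supported on finitely many linear subspaces
which meet $M$, each of some codimension $c\leq p/2$, and such that the restriction of
$\CL$ to it has width at most $f(p-2c)$.}

$(b')$ {\it Statement $(b)$ holds for all free and all aspherical arrangements of rank
greater than $f(p)$.}

These are Theorem 3.4 and Corollary 4.3(a). The coefficient field in $(a')$ is
arbitrary, and $\CL$ need not belong to a positive dimensional family.

A well known question asks whether the Betti numbers of $F$ are determined by the
intersection lattice. We answer it for $b_2(F)$, by an explicit formula, for all
arrangements of rank greater than $f(2)$; see Corollary 4.3(b).

We do not determine the best possible $f$. It is at least $4p$, see 4.4.

\pt{1.1. Arrangements and weights.} Fix a coefficient field $k$ and a countable subfield
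$E\subset\BC$. Every arrangement is defined over such a subfield, and a real arrangement
over one contained in $\BR$.

Let $T$ be a finite dimensional $E$-vector space, whose elements we regard as linear
forms on
$$
V=V_T=\Hom_E(T,\BC).
$$
An $E$-subspace $W\subset T$ gives a projection $V\to V_W$ with kernel
$W^\perp=V_{T/W}$. We call the subspaces $W^\perp\subset V$ {\it rational}.

An {\it arrangement} is a finite set $A\subset\BP(T)$. We denote by $M(A)\subset V$ the
complement of its hyperplanes and by $\sn A\subset T$ its span. The {\it rank} of $A$ is
$\dim\sn A$. We put $A_W=A\cap\BP(W)$.

A {\it weight} is a function $\chi:\BP(T)\to k^*$ whose support
$S=\{\ell\ |\ \chi(\ell)\neq1\}$ is finite. For $A\supset S$ it defines a local system
$\CL=\CL_\chi$ on $M(A)$, with monodromy $\chi(\ell)$ around $\ell=0$. All rank one
local systems arise in this way. The width is $\wdt\chi=\dim\sn S$.

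Let $\chi_W$ be the restriction of $\chi$ to $\BP(W)$. If $A_W=\emptyset$, that is, if
$W^\perp$ meets $M(A)$, define a weight $\chi^W$ on $\BP(T/W)$ by
$$
\chi^W(m)=\prod_{\ell\in S,\ \ell\mapsto m}\chi(\ell).
$$
It is the weight of the restriction of $\CL$ to $W^\perp\cap M(A)$.

\pt{1.2. Elementary sets and the function $f$.} Let $\Pi\subset\BP(T)$ be finite. A
subset $B\subset\Pi$ is {\it elementary} if it is linearly independent and its span
contains no other point of $\Pi$. Subsets of elementary sets are elementary. Put
$$
s(m)=2(m-1)\quad\text{if }E\subset\BR,\qquad s(m)=900(m-1)\quad\text{otherwise}.
$$

{\bf 1.2.1.} {\it If $\dim\sn\Pi>s(m)$, then $\Pi$ has an elementary subset with $m$
points.}

The real case is due to Hansen and to Bonnice and Edelstein [H], [BE]. In the complex
case the bounds of [DSW] and [GK] are exponential in $m$. They would suffice for the
existence of $f$; to keep $f$ quadratic we prove 1.2.1 in the Appendix.

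Define
$$
f(0)=0,\qquad f(p)=f(p-1)+p+1+s(2p+1).
\eqno{(1.2.2)}
$$
Thus $f(p)=(5p^2+7p)/2$ for real arrangements, and $f(p)\leq1802\,p^2$ in general.

\pt{1.3. Generic cohomology.} The example in 1.0 suggests removing further hyperplanes.
So we define
$$
G^p(T,\chi)=\varinjlim_{A\supset S}H^p(M(A),\CL_\chi).
$$
For these groups $(a)$ is true as stated (Theorem 3.2), and $(a')$ follows by filtering
by codimension of supports, as in [BO].

The proof of Theorem 3.2 has three steps. A nonzero class has a nonzero germ along some
$W^\perp$ of bounded codimension. If $\chi$ is wide, then 1.2.1 gives a larger space
$W'\supset W$ in which the forms of $S$ point, modulo $W$, in $2p+1$ independent
directions and in no others. Finally, such a configuration has no generic cohomology in
degree $p$, which contradicts the first step.

The scheme of finding a subspace of small dimension and applying a Sylvester--Gallai
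theorem modulo it is that of Saxena and Seshadhri [SS], who, following [KS], bound the
rank of a vanishing sum of products of linear forms. Artin vanishing is used much as in
[CDO]. Lemma 2.1 is a variant of Katz's exactness criterion for additive convolution
[K, 2.6].

\medskip

{\it Plan of the paper}

\S 2 treats weights with independent directions, and \S 3 arbitrary weights. In \S 4 we
turn to free and aspherical arrangements and to Milnor fibres. The Appendix contains the
complex case of 1.2.1.

\sect{\S 2. The case of independent directions}

{\bf 2.0. Setup.} For $1\leq i\leq m$ let $C_i$ be the complement of a finite subset of
$\BC$, and let $\CL_i$ be a nontrivial rank one local system on $C_i$. Put
$$
D=C_1\times\ldots\times C_m,\qquad \CL=\CL_1\boxtimes\ldots\boxtimes\CL_m .
$$
Let $\CP_i$ be the derived direct image of $\CL_i[1]$ on $\BC$. It is a perverse sheaf.

The symbols ${}^{\mathfrak p}D^{\geq a}$ and ${}^{\mathfrak p}H^a$ refer to the middle
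perverse $t$-structure on algebraically constructible complexes. We use the following
facts from [BBD, Ch.~4].

(P1) If $\sigma$ is smooth with connected fibres of dimension one and $\CG$ is perverse,
then $R\sigma_*\CG\in{}^{\mathfrak p}D^{\geq-1}$, and
$\sigma^*({}^{\mathfrak p}H^{-1}R\sigma_*\CG)[1]$ is a subobject of $\CG$.

(P2) The nearby cycle functor, shifted by $[-1]$, is exact on perverse sheaves.

(P3) Direct image under an open embedding preserves ${}^{\mathfrak p}D^{\geq0}$.
Restriction to the zero set of a function sends ${}^{\mathfrak p}D^{\geq0}$ to
${}^{\mathfrak p}D^{\geq-1}$.

(P4) If $X$ is affine and $\CG\in{}^{\mathfrak p}D^{\geq0}$, then $H^i_c(X,\CG)=0$ for
$i<0$.

\pt{2.1. Lemma.} {\it For every linear map $\varphi:\BC^m\to\BC^c$ we have
$$
R\varphi_*(\CP_1\boxtimes\ldots\boxtimes\CP_m)\in{}^{\mathfrak p}D^{\geq0}.
$$}

{\bf Proof.} Write $\varphi(x)=\sum x_iv_i$ and define
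$$
\sigma_i:\BC^c\times\BC\lra\BC^c,\qquad \sigma_i(u,x)=u+xv_i .
$$
By the K\"unneth formula, our complex is obtained from the skyscraper sheaf at $0$ by
applying in turn the functors $\CG\mapsto R\sigma_{i*}(\CG\boxtimes\CP_i)$. So it is
enough to show that each of them sends a perverse sheaf $\CG$ into
${}^{\mathfrak p}D^{\geq0}$.

Let $\CN={}^{\mathfrak p}H^{-1}R\sigma_{i*}(\CG\boxtimes\CP_i)$. By (P1) we must show
that $\CN=0$, and we have an embedding
$$
\sigma_i^*\CN[1]\hookrightarrow\CG\boxtimes\CP_i .
$$
Choose a puncture $x_0$ of $C_i$ at which $\CL_i$ has nontrivial monodromy, and take
nearby cycles for the function $x-x_0$. In the coordinates $(u+xv_i,x)$ the left hand
side is constant in $x$, so its nearby cycles are isomorphic to $\CN$, with trivial
monodromy. On the nearby cycles of the right hand side the monodromy is a scalar
different from $1$. By (P2) the former embed in the latter, compatibly with monodromy.
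Hence $\CN=0$. $\square$

\pt{2.2. Corollary.} (a) {\it If $\Lambda\subset\BC^m$ is an affine subspace of
codimension $c$, then $H^a(\Lambda\cap D,\CL)=0$ for $a<m-2c$.}

(b) {\it If $N\subset D$ is the complement of finitely many affine hyperplanes, then
$H^j(N,\CL)=0$ for $2j<m$.}

{\bf Proof.} (a) Write $\Lambda=\varphi^{-1}(b)$ with $\varphi:\BC^m\to\BC^c$
surjective. The costalk at $b$ of the complex in 2.1 is
$$
R\Gamma_{\Lambda\cap D}(D,\CL)[m]=R\Gamma(\Lambda\cap D,\CL)[m-2c].
$$
Costalks of objects of ${}^{\mathfrak p}D^{\geq0}$ have no cohomology in negative
degrees.

(b) Let $\iota:N\to D$ be the inclusion. By Brieskorn's lemma [OT, Ch.~5],
$R^c\iota_*\CL$ is a direct sum of sheaves $\CL|_{\Lambda\cap D}$, where $\Lambda$ is an
intersection of the removed hyperplanes and has codimension $c$. So the terms of total
degree $j$ in the Leray spectral sequence are sums of groups
$H^{j-c}(\Lambda\cap D,\CL)$ with $c\leq j$. By (a) they vanish when $j+c<m$. $\square$

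\pt{2.3. Adapted arrangements.} Let $W\subset T$. Call $A$ {\it adapted} to $W$ if $W$,
and all the spaces $\sn B\cap W$ with $B\subset A$, are spanned by elements of $A$.
Every arrangement is contained in an adapted one: add bases of $W$ and of the spaces
$\sn B\cap W$ with $B\subset A\setminus A_W$.

If $A$ is adapted, then $W^\perp$ is a modular flat, and the projection
$$
\pi:M(A)\lra M(A_W)
\eqno{(2.3.1)}
$$
is a fibre bundle [P], [FP]. Its fibre is the complement of an arrangement in an affine
space parallel to $W^\perp$, with one hyperplane for each element of $A\setminus A_W$.
The flats of this affine arrangement correspond to the subspaces $Y\subset T$ which are
spanned by elements of $A$ and satisfy $Y\cap W=0$.

\pt{2.4. Theorem.} {\it Let $W\subset T$ have codimension $m$. Suppose that the image of
$S\setminus S_W$ in $\BP(T/W)$ consists of $m$ independent points. Then $G^p(T,\chi)=0$
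for $2p<m$.}

{\bf Proof.} Let $A\supset S$ be adapted to $W$. Lift the $m$ points to forms
$x_1,\ldots,x_m$, and use these as coordinates on a fibre of (2.3.1). The elements of
$S\setminus S_W$ cut out distinct hyperplanes $x_i=\text{const}$, at least one for each
$i$. Around all the other hyperplanes of the fibre the monodromy is trivial. So 2.2(b)
applies, and the fibre has no cohomology in degrees $\leq p$. By the Leray spectral
sequence $H^p(M(A),\CL)=0$. $\square$

\pt{2.5. Example.} The passage to the limit in 2.4 is necessary. Let $m\geq2$ and
$k=\BC$. Let $A$ consist of the $2m$ forms $x_i$, $x_i-z$, and let $\chi=-1$ on $A$. Put
$M=M(A)$ and $M^+=M\setminus\{z=0\}$.

We have $M^+\cong\BC^*\times(\BC\setminus\{0,1\})^m$, and $\CL$ is nontrivial on each of
the last $m$ factors. So $H^1(M^+,\CL)=0$. On $M\cap\{z=0\}$ the local system is
trivial. The Gysin sequence gives an embedding
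$$
\BC=H^0(M\cap\{z=0\},\CL)\hookrightarrow H^2(M,\CL),
$$
although $\wdt\chi=m+1$. By (4.3.1) below, $-1$ is an eigenvalue of the monodromy on
$H^2(F;\BC)$.

\sect{\S 3. The general case}

{\bf 3.1. Germs.} For $y\in V$ put $W_y=\{\ell\in T\ |\ \ell(y)=0\}$. Since $E$ is
countable, every subspace of $T$ is of this form.

For $A\supset S$ let $K_A$ be the derived direct image of $\CL$ under
$M(A)\hookrightarrow V$. Its cohomology sheaves $\CH^p(K_A)$ are locally constant on the
strata of $A$, and these strata are connected. The intersection of $M(A)$ with a small
ball around $y$ projects to $M(A_{W_y})$ by a homotopy equivalence. Therefore
$$
\varinjlim_A\CH^p(K_A)_y\cong G^p(W_y,\chi_{W_y}).
\eqno{(3.1.1)}
$$
A class $\alpha\in G^p(T,\chi)$ has a germ $\alpha_y$ in this group, and
$\alpha_0=\alpha$.

{\bf 3.1.2.} {\it If $W_y\subset W_{y'}$ and $\alpha_{y'}=0$, then $\alpha_y=0$.}

Indeed, for some $A$ the class $\alpha$ is represented by a section of $\CH^p(K_A)$
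which vanishes near $y'$. The stratum of $y$ has $y'$ in its closure, so the section
vanishes on this stratum.

We say that $\alpha$ {\it survives} at $W$ if $\alpha_y\neq0$ when $W_y=W$. By 3.1.2
this does not depend on $y$, and then $\alpha$ survives at every larger subspace.

{\bf 3.1.3.} {\it Let $W'\subset W=W_y$. If $\alpha$ does not survive at $W'$, then
neither does $\alpha_y\in G^p(W,\chi_W)$.}

Indeed, for large $A$ the section of $\CH^p(K_A)$ which represents $\alpha$ vanishes on
the stratum containing the general points of $W'^\perp$. Near $y$, this section and this
stratum are the pull-backs of the corresponding ones for $\alpha_y$ on $V_W$.

\pt{3.2. Theorem.} {\it If $G^p(T,\chi)\neq0$, then $\wdt\chi\leq f(p)$.}

{\bf Proof.} The case $p=0$ is clear. Let $p\geq1$, and assume the theorem in all
smaller degrees.

{\bf 3.2.1. Lemma.} {\it Let $\alpha\in G^p(T,\chi)$ be nonzero, with $\alpha_y=0$ for
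all $y\neq0$. Then}
$$
\dim T\leq f(p-1)+p+1 .
$$

{\bf Proof of the lemma.} Put $r=\dim T$, and let $\Sigma\subset V$ be a sphere centred
at $0$.

{\it First case: $S$ spans $T$.} Suppose that $r>f(p-1)+p+1$. We stratify $V$ by the
arrangement $S$. Let $X\neq\{0\}$ be a stratum, of codimension $c$. It is an affine
variety which does not contain $0$. By (P3), for every $A\supset S$,
$$
K_A|_X\in{}^{\mathfrak p}D^{\geq r-c}.
$$
So $H^i_c(X,K_A)=0$ for $i<r-c$, by (P4). Since $X\cong(X\cap\Sigma)\times\BR$ and $K_A$
is constant along rays, we obtain
$$
H^i_c(X\cap\Sigma,K_A)=0\qquad\text{for }i<r-c-1 .
$$
If $c\leq f(p-1)$, this range includes $i=p$.

Let $\Sigma'\subset\Sigma$ be the union of the strata of codimension greater than
$f(p-1)$. It is closed, and we have just shown that $H^p_c(\Sigma\setminus\Sigma',K_A)=0$.
Hence the restriction
$$
H^p(M(A),\CL)=H^p(\Sigma,K_A)\lra H^p(\Sigma',K_A)
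\eqno{(3.2.2)}
$$
is injective.

For $y\in\Sigma'$ the weight $\chi_{W_y}$ has width greater than $f(p-1)$. By (3.1.1)
and the induction hypothesis, the sheaves $\varinjlim\CH^j(K_A)$ vanish on $\Sigma'$ for
$j<p$. As $\Sigma'$ is compact, its cohomology commutes with filtered direct limits. The
limit of the hypercohomology spectral sequences therefore gives
$$
\varinjlim_AH^p(\Sigma',K_A)=H^0\bigl(\Sigma',\varinjlim_A\CH^p(K_A)\bigr).
$$
The image of $\alpha$ in this group is zero, because all its germs are. By (3.2.2) we get
$\alpha=0$, a contradiction.

{\it Second case: $W=\sn S$ has codimension $m\geq1$.} By compactness of $\Sigma$, we can
choose $A$ such that $\alpha$ is represented in $H^p(M(A),\CL)$ by a class with zero
germs at all $y\neq0$. We may assume that $A$ is adapted to $W$. The local system $\CL$
is then a pull-back under (2.3.1).

Let $e_\ell\in H^1(M(A);k)$ be the class of $d\log\ell/2\pi i$, and for an ordered set
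$B\subset A$ let $e_B$ be the product of the $e_\ell$, $\ell\in B$. By the theorems of
Brieskorn and Orlik--Solomon [OT, Ch.~3 and 5], the cohomology of the fibre of $\pi$ is
a direct sum over its flats $Y$, see 2.3. The summand of $Y$ depends only on $A_Y$, and
it has a basis of monomials $e_B$ in which $B$ is a basis of $Y$. Fix such bases. By the
Leray--Hirsch theorem we can write uniquely
$$
\alpha=\sum_Be_B\cup\pi^*\beta_B,\qquad\beta_B\in H^{p-|B|}(M(A_W),\CL).
\eqno{(3.2.3)}
$$

Suppose that $|B|<m$, and put $W'=W+\sn B\neq T$. Take $y$ with $W_y=W'$; then $y\neq0$.
The classes $e_\ell$ with $\ell\notin W'$ vanish near $y$. So the germ of (3.2.3) at $y$
is the sum of the terms whose index set lies in $W'$. This sum is the Leray--Hirsch
expansion of the germ for the arrangement $A_{W'}$. The germ is zero, so $\beta_B=0$.

Only the terms with $|B|=m$ remain. Since $\alpha$ is nonzero in the limit, one of these
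$\beta_B$ is nonzero in $G^{p-m}(W,\chi_W)$. Thus $m\leq p$, and
$\dim W\leq f(p-m)$ by induction. So $r\leq f(p-1)+p$. This proves the lemma. $\square$

We return to the theorem. Let $\alpha\in G^p(T,\chi)$ be nonzero, and let $W=W_y$ be a
minimal subspace at which $\alpha$ survives. By 3.1.3 the lemma applies to $\alpha_y$,
so
$$
\dim W\leq f(p-1)+p+1 .
$$
Suppose that $\wdt\chi>f(p)$. By (1.2.2), the image of $S\setminus S_W$ in $\BP(T/W)$
has rank greater than $s(2p+1)$. By 1.2.1 it has an elementary subset with $2p+1$ points.
Let $W'\supset W$ be the preimage of the span of this subset. Theorem 2.4 gives
$G^p(W',\chi_{W'})=0$. But $\alpha$ survives at $W'$, which is a contradiction.
$\square$

\pt{3.3. Filtration by supports.} Fix $A\supset S$ and put $M=M(A)$. Let $O\subset M$ be
the complement of finitely many rational subspaces. Define
$$
H^p_{[c]}(O)=\varinjlim_ZH^p_{Z\cap O}(O,\CL),
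$$
where $Z$ runs over the finite unions of rational subspaces of codimension $\geq c$. Then
$H^p_{[0]}(O)=H^p(O,\CL)$, and $H^p_{[c]}(O)=0$ for $c>\dim T$.

After removing suitable subspaces of codimension $\geq c+1$, such a $Z$ becomes a
disjoint union of arrangement complements in subspaces of codimension $c$. So excision
and the Gysin isomorphism give long exact sequences
$$
\ldots\to H^p_{[c+1]}(O)\to H^p_{[c]}(O)\to\bigoplus_WG^{p-2c}(T/W,\chi^W)\to
H^{p+1}_{[c+1]}(O)\to\ldots
\eqno{(3.3.1)}
$$
The sum is over the subspaces $W$ of dimension $c$ such that $W^\perp$ meets $O$. These
sequences are compatible with shrinking $O$.

Call a rational subspace $W^\perp$ of codimension $c$ {\it $p$-special} if it meets $M$
and
$$
2c\leq p,\qquad\wdt\chi^W\leq f(p-2c).
$$

\pt{3.4. Theorem.} {\it Every class in $H^p(M,\CL)$ restricts to zero on the complement
of a finite union of $p$-special subspaces. In particular, if $H^p(M,\CL)\neq0$, then a
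$p$-special subspace exists.}

{\bf Proof.} Let $O$ run over the complements in $M$ of finite unions of $p$-special
subspaces, and pass to the direct limit in (3.3.1). A summand remains in the limit only
if $W^\perp$ is not $p$-special. In that case $G^{p-2c}(T/W,\chi^W)=0$, by Theorem 3.2.
Descending induction on $c$ gives $\varinjlim_OH^p_{[c]}(O)=0$ for all $c$. The case
$c=0$ is the assertion. $\square$

\pt{3.5. Corollary: degree two.} {\it Suppose that $\wdt\chi>f(2)$. Then
$H^0(M,\CL)=H^1(M,\CL)=0$, and $\dim H^2(M,\CL)$ is the number of linear hyperplanes of
$V$, not belonging to $A$, on whose intersection with $M$ the local system $\CL$ is
trivial.}

{\bf Proof.} We have $G^j(T,\chi)=0$ for $j\leq2$, and $H^j_{[c]}(M)=0$ for $j<2c$. So
(3.3.1) gives the vanishing, and also
$$
H^2(M,\CL)\cong H^2_{[1]}(M)\cong\bigoplus_{\dim W=1,\ A_W=\emptyset}G^0(T/W,\chi^W).
$$
A summand is $k$ if $\chi^W$ is trivial, and zero otherwise.

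It remains to see that a hyperplane $z=0$ as in the statement is rational. On it, each
$\ell\in S$ is proportional to some other $\ell'\in S$, so $z$ lies in the
complexification of the plane $\sn{\ell,\ell'}$. Since $\wdt\chi>2$, two of these planes
are distinct, and $z$ spans their intersection. $\square$

\sect{\S 4. Free and aspherical arrangements; Milnor fibres}

{\bf 4.1. Locally formal arrangements.} An arrangement is {\it formal} if every linear
relation among its forms is a sum of relations involving three forms each. It is
{\it locally formal} if all the arrangements $A_W$ are formal.

Free arrangements are formal [Y], and so are aspherical ones [FR]. Freeness passes to
$A_W$ by [OT, Theorem 4.37]. So does asphericity, since $M(A_W)$ is a homotopy retract of
$M(A)$. Thus both classes are locally formal. They include all reflection arrangements,
all supersolvable arrangements and all simplicial arrangements.

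\pt{4.2. Theorem.} {\it Let $A$ be locally formal of rank $r>f(p)$, and suppose that
$\chi$ has support $A$. Then $H^j(M(A),\CL)=0$ for all $j\leq p$.}

{\bf Proof.} Since $f$ is increasing, we may take $j=p$. By Theorem 3.4 it is enough to
show that there is no $p$-special subspace. Suppose that $W^\perp$ is one, of codimension
$c$. Then $c\geq1$, because $\wdt\chi=r>f(p)$.

Let $W'\supset W$ be the preimage of the span of the support of $\chi^W$. We have
$\dim W'\leq c+f(p-2c)$, so (1.2.2) gives $r-\dim W'>s(c+1)$. By 1.2.1 there are
$\ell_0,\ldots,\ell_c\in A$ whose images form an elementary subset, with $c+1$ points, of
the image of $A\setminus A_{W'}$ in $\BP(T/W')$.

Put $Y=W+\sn{\ell_0,\ldots,\ell_c}$, and let $D_i\subset A$ be the set of forms
proportional to $\ell_i$ modulo $W$. The space $Y/W$ embeds in $T/W'$, and
$A_W=\emptyset$. Hence
$$
A_Y=D_0\sqcup\ldots\sqcup D_c .
$$
As $\ell_i\notin W'$, the product of $\chi$ over $D_i$ is $1$. So $D_i$ has at least two
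elements, and $\sn{D_i}\cap W\neq0$.

Consider a relation among three forms of $A_Y$. Reducing modulo $W$, we see that each
$D_i$ which occurs in it occurs at least twice. So the three forms lie in a single $D_i$.
Since $A_Y$ is formal, the sum of the spaces $\sn{D_i}$ is direct. Thus $W$ contains
$c+1$ independent nonzero subspaces, whereas $\dim W=c$. $\square$

\pt{4.3. Corollary: Milnor fibres.} {\it Let $A$ have $n$ hyperplanes and rank $r$. Let
$F=\{\prod_{\ell\in A}\ell=1\}$ be its Milnor fibre, and $U=M(A)/\BC^*$.}

(a) {\it If $A$ is locally formal and $r>f(p)$, then the covering $F\to U$ induces
isomorphisms
$$
H_j(F;\BZ[1/n])\cong H_j(U;\BZ[1/n]),\qquad j\leq p .
$$
In particular the monodromy is trivial on $H^j(F;\BC)$ for $j\leq p$.}

(b) {\it Let $A$ be arbitrary, with $r>f(2)$. Then the monodromy is trivial on
$H^1(F;\BC)$. On $H^2(F;\BC)$, a root of unity of order $d>1$ has multiplicity equal to
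the number of partitions of $A$ into flats of rank two, each of cardinality divisible by
$d$, any two of which span a space of dimension three. In particular $b_2(F)$ is
determined by the intersection lattice.}

(c) {\it Let $A$ be arbitrary, with $r>f(p)$. Then the monodromy is trivial on the
$p$-th step of the Hodge filtration of $H^p(F;\BC)$.}

{\bf Proof.} Let $k$ be algebraically closed, of characteristic not dividing $n$. For
$\lambda^n=1$, the local system whose weight is $\lambda$ on all of $A$ descends to a
local system $\CL_\lambda$ on $U$. Since $F\to U$ is a cyclic covering and
$M(A)\cong U\times\BC^*$, we have
$$
\begin{aligned}
H^j(F;k)&=\bigoplus_{\lambda^n=1}H^j(U,\CL_\lambda),\\
H^j(M(A),\CL_\lambda)&\cong H^j(U,\CL_\lambda)\oplus H^{j-1}(U,\CL_\lambda).
\end{aligned}
\eqno{(4.3.1)}
$$
The first sum is the decomposition into eigenspaces of the monodromy [CS].

(a) Averaging splits the chain complex of $F$ over $\BZ[1/n]$ into that of $U$ and a
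complement. By 4.2 and (4.3.1), the complement has no cohomology in degrees $\leq p$ with
coefficients in any $k$ as above. Its homology is finitely generated, so it vanishes in
these degrees.

(b) Let $\lambda$ have order $d$. We may assume that $d$ divides $n$, as otherwise both
numbers are zero. By 3.5 and (4.3.1), $H^1(U,\CL_\lambda)=0$, and the multiplicity in
degree two is the number of forms $z\notin A$, up to scalars, such that every plane
through $z$ contains a multiple of $d$ elements of $A$. Such a $z$ gives a partition as
in the statement.

Conversely, a partition gives pairwise intersecting lines in $\BP(T)$. They are not
coplanar, since $r>3$, so they pass through a single point $z$. We have $z\notin A$,
because the flats are disjoint. The two constructions are mutually inverse. Finally, the
eigenspace of $1$ is $H^2(U;\BC)$, whose dimension is combinatorial [OT].

(c) Let $\alpha$ belong to the $p$-th step of the Hodge filtration and to
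$H^p(U,\CL_\lambda)$, where $\lambda\neq1$. By Theorem 3.2 it vanishes on $M(A')/\BC^*$
for some $A'\supset A$, hence on a dense Zariski open subset of $F$. It is represented by
a logarithmic $p$-form, and logarithmic forms inject into the cohomology of every such
subset [D, 3.2.13 and 3.2.14]. So $\alpha=0$. $\square$

\pt{4.4. A lower bound for $f$.} Let $A$ be the reflection arrangement $D_4$, and let
$\chi$ be equal on $A$ to a primitive cube root of unity in $\BC$. The hyperplanes of $A$
form three members of a pencil:
$$
(x_1^2-x_2^2)(x_3^2-x_4^2),\qquad(x_1^2-x_3^2)(x_2^2-x_4^2),\qquad
(x_1^2-x_4^2)(x_2^2-x_3^2).
$$
So $\CL$ is pulled back from a sphere with three punctures. The first cohomology of the
latter is one dimensional and injects into $H^1(M(A),\CL)$.

By the K\"unneth formula, the product of $p$ copies of $A$ has nonzero cohomology in
degree $p$. This arrangement is real, free and aspherical, and has rank $4p$. Hence $f(p)$
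cannot be replaced by anything smaller than $4p$ in 4.2 or 4.3(a). We do not know whether
a linear bound holds.

\sect{Appendix}

We prove 1.2.1 over $\BC$. In this Appendix $T$ is a complex vector space, spanned by a
finite set $\Pi\subset\BP(T)$. Lemma A.1 is a form of the scaling theorem of Barthe and
Forster [B], [F]. The use of scaling to count collinear triples goes back to [BDWY] and
[DSW].

\pt{A.1. Lemma.} {\it Let $u_1,\ldots,u_n$ be nonzero vectors in a complex vector space.
Let $\mu$ be a positive integer such that every subspace $X$ contains at most
$\mu\dim X$ of them. Then there is a Hermitian inner product for which the normalized
vectors $\hat u_i$ satisfy}
$$
\sum_{i\neq j}|(\hat u_i,\hat u_j)|^2\leq\mu n .
$$

{\bf Proof.} By the matroid partition theorem [E], the family splits into $\mu$
independent sets $I$. Choose coordinates. For Hermitian matrices $0<P\leq1$ put
$$
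\Phi(P)=\sum_i\log(u_i^*Pu_i)-(\mu+1)\log\det P .
$$
By Hadamard's inequality, $\prod_{i\in I}u_i^*Pu_i$ is at least the Gram determinant of
$I$ with respect to $P$. This is at least a positive constant times $\det P$, because the
eigenvalues of $P$ are at most $1$. So $\Phi(P)\geq-\log\det P-\text{const}$, and $\Phi$
attains its minimum at some $P$.

Use the inner product defined by this $P$. Differentiating $\Phi$ along
$P-\varepsilon Pxx^*P$, $\varepsilon\geq0$, gives
$\sum_i|(x,\hat u_i)|^2\leq(\mu+1)(x,x)$ for all $x$. Now take $x=\hat u_j$ and sum over
$j$. $\square$

\pt{A.2. Lemma.} {\it Let $X\subset X'$ be subspaces of $T$, let $Q$ be the set of points
of $\Pi$ in $X'$ but not in $X$, and let $n=|Q|>0$. Let $\lambda$ be a positive integer.
Assume that:}

(i) {\it every $Y$ with $X\subset Y\subset X'$ contains at most $\lambda\dim(Y/X)$ points
of $Q$;}

(ii) {\it at most $n/4$ points of $\Pi$ lie outside $X'$.}

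{\it Let $B^\circ\subset\Pi$ be elementary, with $\sn{B^\circ}\cap X'=0$. Then there is a
set $B\subset Q$, independent modulo $X$, such that $B^\circ\cup B$ is elementary and
$|B|>n/(72\lambda)$.}

{\bf Proof.} We choose points $v_1,v_2,\ldots$ of $Q$ one at a time, keeping
$B^\circ\cup B_j$ elementary, where $B_j=\{v_1,\ldots,v_j\}$. We also choose subspaces
$X=Y_0\subset Y_1\subset\ldots\subset X'$, and we take $v_j\notin Y_{j-1}$. Namely, $Y_j$
maximizes
$$
e(Y)=|Q\cap Y|-2\lambda\dim(Y/X)
$$
among the subspaces of $X'$ which contain $Y_{j-1}$ and $v_j$. Then
$e(Y_j)\geq-2\lambda j$, while $e(Y_j)\leq-|Q\cap Y_j|$ by (i). So
$$
|Q\cap Y_j|\leq2\lambda j .
\eqno{(A.2.1)}
$$
By maximality, or by (i) if $j=0$, the images of the points of $Q\setminus Y_j$ in
$X'/Y_j$ satisfy the hypothesis of A.1 with $\mu=2\lambda$. We use the inner product on
$X'/Y_j$ given by that lemma.

Call $a\in Q\setminus Y_j$ {\it good} if $B_j\cup\{a\}$ is elementary, and
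{\it admissible} if $B^\circ\cup B_j\cup\{a\}$ is elementary. We shall arrange that at
most $16\lambda j$ points of $Q\setminus Y_j$ fail to be good. This holds for $j=0$.

Let $a$ be good but not admissible. Since
$\sn{B^\circ,B_j,a}\cap X'=\sn{B_j,a}$, an extra point $b$ of $\Pi$ in
$\sn{B^\circ,B_j,a}$ lies outside $X'$. We have
$\sn{B^\circ,B_j,a}=\sn{B^\circ,B_j,b}$, so $b$ determines $\sn{B_j,a}$ and hence $a$.
By (ii) and (A.2.1), the number of admissible points is therefore at least
$$
n-2\lambda j-16\lambda j-n/4 .
$$
This is at least $n/2$ as long as $j\leq n/(72\lambda)$.

Call two good points $v,a$ {\it partners} if they are independent modulo $Y_j$ and
$B_j\cup\{v,a\}$ is not elementary. Then the plane
$\Omega=\sn{B_j,v,a}/\sn{B_j}$ embeds in $X'/Y_j$, and it contains the image of a third
point of $Q\setminus Y_j$, proportional neither to $v$ nor to $a$. Let $Q_\Omega$ be the
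set of good points with image in $\Omega$; if there are only two, add such a third point.
The points of $Q_\Omega$ are pairwise independent in $\Omega$, so any two of them
determine $\Omega$. For $q=|Q_\Omega|\geq3$ unit vectors in a plane we have
$$
\sum_{a\neq b}|(\hat a,\hat b)|^2\geq\frac{q^2}2-q\geq\frac{q(q-1)}4 .
$$
Summing over $\Omega$ and using A.1, we find at most $8\lambda n$ ordered pairs of
partners.

So if $j\leq n/(72\lambda)$, some admissible point has at most $16\lambda$ partners. Take
it as $v_{j+1}$. A point outside $Y_{j+1}$ which ceases to be good is a partner of
$v_{j+1}$, so the required bound is preserved. The process thus produces more than
$n/(72\lambda)$ points. $\square$

\pt{A.3. Proof of 1.2.1.} For $i\geq0$ choose a subspace $X_i$ maximizing
$$
g_i(X)=|\Pi\cap X|-2^i\dim X .
$$
We can take $X_0=T$, and $X_i=0$ for large $i$. For any $X,Y$ we have
$$
g_i(X+Y)+g_{i+1}(X\cap Y)\geq g_i(X)+g_{i+1}(Y)+2^i\dim(Y/X\cap Y),
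$$
which shows that $X_{i+1}\subset X_i$. Put $n_i=|\Pi\setminus X_i|$. The inequality
$g_i(X_i)\geq g_i(X_{i+1})$ says that $n_{i+1}-n_i\geq2^i\dim(X_i/X_{i+1})$. Hence
$$
\dim T\leq\sum_{i\geq0}2^{-i}(n_{i+1}-n_i)=\sum_{i\geq1}2^{-i}n_i .
$$
Put $i_0=0$. Let $i_{t}$ be the first index $i$ with $n_i>0$ and $n_i\geq5n_{i_{t-1}}$,
as long as there is one. Grouping the terms of the last sum, we get
$$
\dim T\leq10\sum_{t\geq1}2^{-i_t}n_{i_t}.
$$
Start with $B^\circ=\emptyset$, and apply A.2 for $t=1,2,\ldots$, with
$$
X=X_{i_t},\qquad X'=X_{i_{t-1}},\qquad\lambda=2^{i_t}.
$$
Condition (i) holds because $X$ maximizes $g_{i_t}$. Condition (ii) holds by the choice
of $i_t$, which also gives $n\geq\frac45n_{i_t}$. After this step the span of the
elementary set meets $X_{i_t}$ trivially, as the next step requires.

Step $t$ adds more than $2^{-i_t}n_{i_t}/90$ points. So for $T\neq0$ we obtain an
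elementary set with more than $\dim T/900$ points. $\square$

\sect{References}

[B] F.~Barthe, On a reverse form of the Brascamp--Lieb inequality, {\it Invent. Math.}
{\bf 134} (1998), 335--361.

[BBD] A.~Beilinson, J.~Bernstein, P.~Deligne, Faisceaux pervers, {\it Ast\'erisque}
{\bf 100} (1982).

[BDWY] B.~Barak, Z.~Dvir, A.~Wigderson, A.~Yehudayoff, Rank bounds for design matrices
with applications to combinatorial geometry and locally correctable codes, Proc. 43rd
STOC (2011), 519--528.

[BE] W.~Bonnice, M.~Edelstein, Flats associated with finite sets in $\BP^d$, {\it Nieuw
Arch. Wisk.} {\bf 15} (1967), 11--14.

[BO] S.~Bloch, A.~Ogus, Gersten's conjecture and the homology of schemes, {\it Ann. Sci.
\'Ecole Norm. Sup.} {\bf 7} (1974), 181--201.

[CDO] D.~Cohen, A.~Dimca, P.~Orlik, Nonresonance conditions for arrangements, {\it Ann.
Inst. Fourier} {\bf 53} (2003), 1883--1896.

[CS] D.~Cohen, A.~Suciu, On Milnor fibrations of arrangements, {\it J. London Math. Soc.}
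{\bf 51} (1995), 105--119.

[D] P.~Deligne, Th\'eorie de Hodge II, {\it Publ. Math. IH\'ES} {\bf 40} (1971), 5--57.

[DL] A.~Dimca, G.~Lehrer, On the cohomology of the Milnor fibre of a hyperplane
arrangement, arXiv:1307.3847.

[DSW] Z.~Dvir, S.~Saraf, A.~Wigderson, Improved rank bounds for design matrices and a new
proof of Kelly's theorem, {\it Forum Math. Sigma} {\bf 2} (2014), e4.

[E] J.~Edmonds, Minimum partition of a matroid into independent subsets, {\it J. Res.
Nat. Bur. Standards} {\bf 69B} (1965), 67--72.

[F] J.~Forster, A linear lower bound on the unbounded error probabilistic communication
complexity, {\it J. Comput. System Sci.} {\bf 65} (2002), 612--625.

[FP] M.~Falk, N.~Proudfoot, Parallel connections and bundles of arrangements,
{\it Topology Appl.} {\bf 118} (2002), 65--83.

[FR] M.~Falk, R.~Randell, On the homotopy theory of arrangements, {\it Adv. Stud. Pure
Math.} {\bf 8} (1987), 101--124.

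[FY] M.~Falk, S.~Yuzvinsky, Multinets, resonance varieties, and pencils of plane curves,
{\it Compos. Math.} {\bf 143} (2007), 1069--1088.

[GK] J.~Geelen, M.~Kroeker, A Sylvester--Gallai-type theorem for complex-representable
matroids, arXiv:2212.03307.

[H] S.~Hansen, A generalization of a theorem of Sylvester on the lines determined by a
finite point set, {\it Math. Scand.} {\bf 16} (1965), 175--180.

[K] N.~Katz, Rigid local systems, Ann. of Math. Studies {\bf 139}, Princeton University
Press, 1996.

[KS] N.~Kayal, S.~Saraf, Blackbox polynomial identity testing for depth 3 circuits, Proc.
50th FOCS (2009), 198--207.

[OT] P.~Orlik, H.~Terao, Arrangements of hyperplanes, Springer-Verlag, Berlin, 1992.

[P] L.~Paris, Intersection subgroups of complex hyperplane arrangements, {\it Topology
Appl.} {\bf 105} (2000), 319--343.

[PY] J.~V.~Pereira, S.~Yuzvinsky, Completely reducible hypersurfaces in a pencil,
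{\it Adv. Math.} {\bf 219} (2008), 672--688.

[Se] S.~Settepanella, A stability-like theorem for cohomology of pure braid groups of the
series $A$, $B$ and $D$, {\it Topology Appl.} {\bf 139} (2004), 37--47.

[SS] N.~Saxena, C.~Seshadhri, From Sylvester--Gallai configurations to rank bounds:
improved blackbox identity test for depth-3 circuits, {\it J. ACM} {\bf 60} (2013),
Article 33.

[Y] S.~Yuzvinsky, The first two obstructions to the freeness of arrangements, {\it Trans.
Amer. Math. Soc.} {\bf 335} (1993), 231--244.

\end{document}
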